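\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\wid}{\operatorname{width}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{claim}{Claim}
\newtheorem{corollary}{Corollary}

\begin{document}
\title{Dimensionality Reduction Using Coresets:\\ Every Exponent, No Logarithmic Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every $p>0$, every matrix has a weighted subset of $O_p(k^{\max\{1,p/2\}}/\eps^2)$ rows that approximates, within a factor $1\pm\eps$, the sum of the $p$th powers of the distances from its rows to every $k$-dimensional subspace. This was known for $p=2$; for other exponents the best bounds carried logarithmic factors. The size is optimal up to a constant for all $k$ and all small $\eps$ when $p\le2$, and for small $\eps\ge k^{-1/2}$ when $p>2$. Some restriction on $\eps$ is necessary: for $p>2$ and $\eps$ small enough in terms of $k$, the optimal size is $\Theta_p(k^{\max\{1,p/2-1\}}/\eps^2)$. The upper bounds come from estimating the volume of the convex hull of all cost vectors.
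\end{abstract}

\section{Introduction}

A basic way to reduce the dimension of a data set is to fit a $k$-dimensional subspace to it. Minimizing the sum of squared distances gives the reduced SVD, and minimizing the sum of $p$th powers gives $\ell_p$ subspace approximation. When the data is large, one would like to solve these problems on a few of the input points.

\begin{definition}[$(\eps,k,p)$-Coreset]
Let $A\in\R^{n\times d}$ have rows $a_1,\dots,a_n$, and let $1\le k<d$, $p>0$ and $\eps\in(0,1]$. Write $\cost(F)=\sum_i\dist(a_i,F)^p$. An $(\eps,k,p)$-coreset for $A$ is a vector $w\in[0,\infty)^n$ such that
\[
\Big|\sum_i w_i\dist(a_i,F)^p-\cost(F)\Big|\le\eps\cost(F)
\]
for every $k$-dimensional linear subspace $F$. Its size is the number of nonzero weights. We denote by $N_p(k,\eps)$ the least size that suffices for all matrices, of all dimensions.
\end{definition}

The main theorem of Feldman, Volkov and Rus~\cite{FVR} states that $N_2(k,\eps)=O(k/\eps^2)$; see also~\cite{CEMMP}. We extend it to every exponent, with a constant depending only on $p$.

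\begin{theorem}\label{thm:main}
For every $p>0$, $k\ge1$ and $\eps\in(0,1]$, we have $N_p(k,\eps)\le C_p\,k^{\max\{1,p/2\}}/\eps^2$.
\end{theorem}

\subsection{Why Other Exponents?}

\textbf{Robustness.} An exponent $p<2$ limits the influence of outliers, while $p>2$ emphasizes the points that are fitted worst. In both cases a coreset consists of input rows, so it preserves their sparsity and can be used under any constraint on $F$.

\textbf{Subspace embeddings.} For $k=d-1$ the queries are hyperplanes, and Theorem~\ref{thm:main} reads as follows.

\begin{corollary}\label{cor}
For every $p>0$ and $A\in\R^{n\times d}$ there are nonnegative weights, $O_p(d^{\max\{1,p/2\}}/\eps^2)$ of them nonzero, such that $\sum_iw_i|\ip{a_i}{x}|^p=(1\pm\eps)\|Ax\|_p^p$ for all $x$.
\end{corollary}

To our knowledge even this case is new for $p<1$, and for every $p>2$ that is not an even integer.

\subsection{Our contribution}

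\textbf{Optimality.} Theorem~\ref{thm:main} is tight for $p\le2$. For $p>2$ it is tight when $\eps\ge k^{-1/2}$.

\begin{theorem}\label{thm:lower}
For every $p>0$ there is $c_p>0$ such that $N_p(k,\eps)\ge c_pk/\eps^2$ for all $k\ge1$ and $\eps\le c_p$. If $p>2$, then also $N_p(k,\eps)\ge c_pk^{p/2}\min\{\eps^{-2},k\}$.
\end{theorem}

\textbf{High accuracy.} One might expect $k^{p/2}/\eps^2$ to be the right order for all $\eps$ when $p>2$. This is false.

\begin{theorem}\label{thm:small}
For $p>2$ and $k\ge1$ there is $\eps_0(k,p)>0$ such that $N_p(k,\eps)=\Theta_p(k^{\max\{1,p/2-1\}}/\eps^2)$ for $\eps\le\eps_0(k,p)$.
\end{theorem}

\textbf{Computation.} The upper bounds are existence results. We do not give a polynomial time construction.

\subsection{Related Work}

\textbf{Coresets.} For $p=2$, Cohen et al.~\cite{CEMMP} obtain size $O(k/\eps^2)$ by the barrier method of~\cite{BSS}. For general $p\ge1$, Sohler and Woodruff~\cite{SW} gave summaries of size independent of $n$ and $d$ that use modified points. Woodruff and Yasuda~\cite{WY} obtained row subsets with nearly optimal dependence on $k$. The best previous bound, $\tilde O_p(k^{\max\{1,p/2\}}/\eps^2)$, is due to Lin, Mirrokni and Woodruff~\cite{LMW}. It hides logarithmic factors, and it comes with a fast algorithm.

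\textbf{Embeddings.} The bound of Corollary~\ref{cor} was known for $p=2$~\cite{BSS}, for even $p$~\cite{Sch}, for $p=1$~\cite{RR1}, and for $1<p<2$~\cite{DK1}. For $p<1$, Dai and Kosov~\cite{DK2} obtain $O_p(d\eps^{-2/p}\log^{1/p}(2/\eps))$. For $p>2$, Pellegrino and Teixeira~\cite{PT} obtain $O_{p,\sigma}(d^{p/2}\eps^{-2-\sigma})$ for every $\sigma>0$, and leave the dependence on $\eps$ open. Dai and Kosov~\cite{DK3} prove an equal-weight version for fixed $\eps$. Our Claim~\ref{cl:local} adapts the constructions of these last two papers.

\textbf{Lower bounds.} Bounds of order $d/\eps^2$, up to logarithms, are known for subspace embeddings when $p$ is not even~\cite{LWW,Li}. For $p>2$ the order $d^{p/2}$ is classical, and~\cite{PT} proves $\Omega(d^{p/2}/\eps)$ for the related problem of $p$-summing norms. We know of no earlier lower bound of order $d^{p/2}/\eps^2$.

\textbf{Techniques.} Sparsification by repeated partial coloring is used in~\cite{RR0,RR1}, and partial colorings are obtained from the size of a polar body in~\cite{DJR}. For $p\le2$ we combine stable sketches~\cite{Indyk} with the principle that information bounds selection bias~\cite{RZ}.

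\section{Coreset Constructions from Volume}\label{sec:volume}

\textbf{Notation.} We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|_F$ for the Frobenius norm, $\circ$ for the entrywise product, and $P_F$ for the orthogonal projection onto $F$. The constants $c,C$ and those hidden by $\lesssim$ depend only on $p$, unless stated otherwise. The standard Gaussian measure is $\gamma$. For compact $K\subset\R^m$ put $\wid(K)=\E\max_{y\in K}\ip gy$, where $g\sim\gamma$. Urysohn's inequality gives
\begin{equation}\label{ury}
\vol(K)^{1/m}\lesssim\wid(K)/m .
\end{equation}
This and the other classical convexity inequalities used below can be found in~\cite{AGM}.

Let $A$ have $m$ rows. The \emph{cost vector} of $F$ is $(\dist(a_i,F)^p)_{i\le m}$. The \emph{cost body} $\cC(A)$ is the closed convex hull of $0$ and all nonzero cost vectors, each divided by the sum of its entries.

\begin{theorem}[Volume Criterion]\label{thm:vol}
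Fix $k,p$ and $D,C_*\ge1$. Suppose that for every $m$ and every matrix $A$ with $m$ rows,
\begin{equation}\label{vol}
\vol(\cC(A))\le C_*\big(\sqrt D\,m^{-3/2}\big)^m .
\end{equation}
Then $N_p(k,\eps)=O(D/\eps^2+\log C_*)$.
\end{theorem}

\begin{proof}
Let $m\ge\log_2C_*$, $\eta=\sqrt{D/m}$ and $t=\eta/m$. The projection of $\cC=\cC(A)$ onto a set $S$ of coordinates lies in the cost body of the rows in $S$. Adding one segment at a time, and using $(m/s)^s\le e^m$, we get
\[
\vol(\cC+[0,t]^m)=\sum_{S\subseteq[m]}t^{m-|S|}\vol_{|S|}(\mathrm{proj}_S\,\cC)\le (Ct)^m .
\]
The simplex $\Delta=\{y\ge0:\sum y_i\le\eta\}$ is covered by $4^m$ translates of $[0,t]^m$. Hence $Z=\cC+\Delta$ also has volume at most $(Ct)^m$. The Rogers--Shephard inequality gives $\vol(Z-Z)\le4^m\vol(Z)$. The Bourgain--Milman inequality states that $\vol(B)\vol(B^\circ)\ge(c/m)^m$ for symmetric convex bodies $B$. So $K=\eta(Z-Z)^\circ$ has volume at least $c^m$. Since $K\subseteq[-1,1]^m$, it follows that $\gamma(K)\ge e^{-Cm}$.

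By~\cite[Theorem 6]{RR2}, for a symmetric convex body with $\gamma(K)\ge e^{-Cm}$ there is $s\in C'K\cap[-1,1]^m$ with at least $m/2$ entries in $\{-1,1\}$, where $C'$ depends only on $C$. Changing the sign of $s$ if necessary, at least $m/4$ entries equal $-1$. The weights $1+s_i$ remove a quarter of the rows and change every cost by a factor $1\pm C'\sqrt{D/m}$.

Absorb the weights into the rows and repeat while $m\ge C''D/\eps^2+\log_2C_*$. The errors are dominated by a geometric series, whose sum is at most $\eps/2$ for large $C''$.
\end{proof}

For Theorem~\ref{thm:main} it remains to prove~\eqref{vol} with $C_*=1$ and $D\lesssim k^{\max\{1,p/2\}}$.

\textbf{Normalization.} Since $\vol(\cC)\le1/m!$, we may assume $m>k$. By approximation it suffices to treat the polytope, still called $\cC$, generated by $0$ and finitely many queries $F_t$ of positive cost. Append a small multiple of the identity matrix to $A$. This changes the polytope arbitrarily little and makes the rows independent. The optimal cost is now positive, and we scale it to be $1$.

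The projections of the rows onto an optimal subspace span it, since an unused direction could be exchanged for a better one. Write $a_i=u_iB+r_i$, where $u_i\in\R^k$ and $u_iB$ is this projection. We choose the coordinates $u_i$ in Lewis position, by minimizing $\sum|u_iH|^p$ over $\det H=1$, differentiating, and rescaling:
\begin{equation}\label{lewis}
\sum_{u_i\ne0}|u_i|^{p-2}u_i^Tu_i=I_k,\qquad\sum_i|u_i|^p=k,\qquad\sum_i|r_i|^p=1 .
\end{equation}
Put $X_F=B(I-P_F)$. Since $|u_iX_F|\le\dist(a_i,F)+|r_i|$ and $\cost(F)\ge1$,
\begin{equation}\label{head}
a_i(I-P_F)=u_iX_F+r_i(I-P_F),\qquad\sum_i|u_iX_F|^p\lesssim\cost(F).
\end{equation}

\subsection{Warm up: the case $0<p\le2$.}

We encode an arbitrary point of $\cC$ by a random vector that carries $O(k)$ bits of information.

\begin{claim}\label{cl:small}
For $0<p\le2$ we have $\vol(\cC)^{1/m}\lesssim\sqrt k\,m^{-3/2}$.
\end{claim}

\begin{proof}
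Let $\tilde a_i=(k^{-1/p}u_i,r_i)\in\R^{k+d}$ and $f_i^0=|\tilde a_i|^p$, so that $\sum f^0_i\le2$. Let $S_t$ be the matrix obtained by stacking $k^{1/p}X_{F_t}$ on $I-P_{F_t}$. Every $f\in\cC$ has the form $f_i=\sum_t\mu_t|\tilde a_iS_t|^p$ with $\mu_t\ge0$ and $\sum\mu_t\cost(F_t)\le1$. In particular $\sum\mu_t\le1$.

Define $\Phi(f)_i=(f_i+f_i^0)^{1/4}$. By the AM--GM inequality, the Jacobian of $\Phi^{-1}$ on $\Phi(\cC)$ is at most $4^m(3/m)^{3m/4}$. By~\eqref{ury} it suffices to prove $\wid(\Phi(\cC))\lesssim\sqrt k\,m^{1/4}$.

Given $g$, choose $\mu$ measurably to maximize $\ip g{\Phi(f)}$. Let $\xi,\xi_0,\xi_1,\dots$ be independent positive variables with Laplace transform $e^{-s^{p/2}}$; for $p=2$ they equal $1$. For $b_t\ge0$, the sum $\sum b_t^{2/p}\xi_t$ has the law of $(\sum b_t)^{2/p}\xi$. Both $\E\xi^{p/4}$ and $\E|\log\xi|$ are finite. Put
\[
\Lambda=\xi_0+\sum_{t\ge1}\mu_t^{2/p}\xi_t,\qquad
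\Sigma=\frac1\Lambda\Big(\xi_0I+\sum_{t\ge1}\mu_t^{2/p}\xi_tS_tS_t^T\Big).
\]
Draw $Y\sim N(0,\Sigma)$ and let $\varphi_i(Y)=|\tilde a_iY|^{p/4}$. By stability,
\[
\E[\Lambda^{p/8}\varphi_i\mid g]=c\,\Phi(f)_i,\qquad\E[\Lambda^{p/4}\varphi_i^2\mid g]=C\,\Phi(f)_i^2 .
\]
Since $|\Phi(f)|^2\le\sqrt{3m}$, Cauchy--Schwarz gives
\begin{equation}\label{bias}
\wid(\Phi(\cC))\lesssim m^{1/4}\big(\E\ip g{\theta(Y)}^2\big)^{1/2},\qquad\theta=\varphi/|\varphi| .
\end{equation}

\textbf{Bound on~\eqref{bias}:} For $u_i\ne0$ let $c_i=|u_i|^p$ and $\hat u_i=u_i/|u_i|$. On $\R^k\times\R^d$ define
\[
q(y,y')=(2\pi)^{-d/2}e^{-|y'|^2/2}\prod_i\big(\pi(1+\ip{\hat u_i}y^2)\big)^{-c_i}.
\]
The geometric Brascamp--Lieb inequality states that $\int\prod\phi(\ip{\hat u_i}y)^{c_i}dy\le1$ for a probability density $\phi$, whenever $\sum c_i\hat u_i^T\hat u_i=I$. Hence $\int q\le1$. For a fixed unit vector $\theta$ we have $\E e^{\ip g\theta^2/4}=\sqrt2$. The variational formula for relative entropy, and its convexity, therefore give
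\[
\tfrac14\E\ip g{\theta(Y)}^2\le\log\sqrt2+\E\,\mathrm{KL}(N(0,\Sigma)\,\|\,q).
\]

Let $\eta=\xi_0/\Lambda$. Then $\Sigma$ is a convex combination of the matrices $\eta I+(1-\eta)S_tS_t^T$. As $S_t^TS_t\succeq I-P_{F_t}$, each of them has $d-k$ eigenvalues at least $1$, and its other $2k$ eigenvalues are at least $\eta$. Concavity of $\log\det$ gives $\det\Sigma\ge\eta^{2k}$. The lower $d\times d$ block of $\Sigma$ is at most $I$, so the terms of order $d$ cancel. With $\Sigma_1$ denoting the upper $k\times k$ block, Jensen's inequality leaves
\[
\mathrm{KL}(N(0,\Sigma)\,\|\,q)\le k\log(1/\eta)+\sum_ic_i\log\big(\pi(1+\hat u_i\Sigma_1\hat u_i^T)\big).
\]
Here $\E\log(1/\eta)\le\E\log(1+\xi/\xi_0)\lesssim1$. Put $H_i=\sum_t\mu_t|u_iX_{F_t}|^p$, so that $\sum H_i\lesssim1$ by~\eqref{head}. Given $g$, the variable $\hat u_i\Sigma_1\hat u_i^T$ is stochastically dominated by $1+(kH_i/c_i)^{2/p}\xi/\xi_0$. So the $i$th summand has conditional mean $\lesssim c_i+kH_i$. The total is $O_p(k)$, as required.
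\end{proof}

\section{Reduction from Coreset to a Gaussian Selection Inequality}\label{sec:red}

From now until Section~\ref{sec:lower}, $p>2$. Stable variables are no longer available. We replace them by the following dimension-free inequality, proved in Section~\ref{sec:proof}.

\begin{theorem}[Selection Inequality]\label{thm:key}
Let $p>2$, and let $u_1,\dots,u_m$ be Euclidean vectors of norm at most $1$. Let $g$ be a standard Gaussian vector in $\R^m$, and let $x$ be a random vector with finitely many values, depending on $g$ in any way. Put $\beta_i=\big\|\E\big[|\ip{u_i}x|^p\mid g\big]\big\|_{L_2}$. Then
\[
\E\sum_ig_i|\ip{u_i}x|^p\lesssim\Big(\E|x|^p\cdot\sum_i\beta_i\Big)^{1/2}.
\]
\end{theorem}

For vectors of arbitrary norm, the inequality holds with $\beta_i(1+|u_i|)^{2p}$ in place of $\beta_i$. To see this, apply it to the vectors $2^{-j}u_i$ with $2^{j-1}\le1+|u_i|<2^j$, and sum a geometric series over $j$.

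\begin{claim}\label{cl:large}
For $p>2$ we have $\vol(\cC)^{1/m}\lesssim\sqrt D\,m^{-3/2}$, where $D=k^{p/2}$.
\end{claim}

\begin{proof}
By~\eqref{lewis} and H\"older's inequality, $\|X\|_F^p\le k^{p/2-1}\sum|u_iX|^p$ for every matrix $X$. Multiply the $u_i$ by $k^{1/2-1/p}$ and divide $X_F$ by the same factor. Then
\begin{equation}\label{resc}
\|X_F\|_F^p\lesssim\cost(F),\qquad\text{and}\quad\omega_i=\frac1m+\frac{|u_i|^p}{D}+|r_i|^p\quad\text{satisfies}\quad\sum_i\omega_i=3 .
\end{equation}
Let $G$ be a standard Gaussian vector in $\R^d$, independent of $g$, and put
\[
\bar u_i=(D\omega_i)^{-1/p}\big(u_i,\sqrt k\,r_i,\ip{r_i}G\big),\qquad x_F=\cost(F)^{-1/p}\big(X_FG,-P_FG/\sqrt k,1\big).
\]
Every fixed moment of $|\bar u_i|$ is bounded, and $\E_G|x_F|^p\lesssim1$. By~\eqref{head}, $\ip{\bar u_i}{x_F}$ is a centered Gaussian whose $p$th absolute moment is $c\dist(a_i,F)^p/(D\omega_i\cost(F))$.

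Cover $\cC$ by the at most $4^m$ sets $\{f\in\cC:f_i\le n_i/m\text{ for all }i\}$, where the $n_i$ are positive integers with $\sum n_i\le2m$. Fix one of these sets, and let $f(g)$ maximize $\sum g_if_i/\omega_i$ over it. Write $f(g)$ as a convex combination of $0$ and the normalized cost vectors. Let $x$ equal $0$ or $x_{F_t}$ with the corresponding probabilities.

Apply Theorem~\ref{thm:key} for each fixed $G$. Minkowski's inequality and comparison of Gaussian moments give $(\E_G\beta_i^2)^{1/2}\lesssim n_i/(mD\omega_i)\le n_i/D$. Averaging over $G$ and using Cauchy--Schwarz twice,
\[
\E\sum_i\frac{g_if_i(g)}{D\omega_i}\lesssim\Big(\E_G\sum_i\beta_i(1+|\bar u_i|)^{2p}\Big)^{1/2}\lesssim\sqrt{m/D}.
\]
So the vectors $(f_i/\omega_i)_i$ form a set of width $\lesssim\sqrt{Dm}$. Apply~\eqref{ury} and $\prod\omega_i\le(3/m)^m$.
\end{proof}

Claims~\ref{cl:small} and~\ref{cl:large}, together with Theorem~\ref{thm:vol}, prove Theorem~\ref{thm:main}.

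\section{Proof of the Selection Inequality}\label{sec:proof}

Let $U$ have rows $u_i$, and put $z=Ux$. Scale $x$ so that $\E|x|^p=1$, and let $L=\sum\beta_i$. For every $\Xi\ge0$,
\begin{equation}\label{H}
\E\big[|z_i|^p\,\Xi(g)\big]\le\beta_i\|\Xi\|_{L_2(\gamma)} .
\end{equation}
If $L\le1$, the theorem follows by taking $\Xi=|g_i|$. Otherwise let $N^p=|x|^p+\|z\|_p^p/L$, so that $1\le\E N^p\le2$. Reweight the probability measure by $N^p/\E N^p$ and replace $x$ by $x/N$. This preserves~\eqref{H} and changes the left side of the theorem by a factor of at most $2$. Now $x$ takes values in the symmetric convex set
\[
T=\{v:|v|\le1,\ \|Uv\|_p^p\le L\},
\]
and we must prove $\E\sum g_i|z_i|^p\lesssim\sqrt L$. The vector $g$ is no longer Gaussian. We will use only~\eqref{H} and $\E|g|^2<\infty$.

We first approximate $z$ by vectors that have short local descriptions. We then replace $|z_i|^p$ by its tangent at the approximate value and chain over the accuracy. The resulting terms are affine in $x$, which is what allows us to avoid any loss.

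\subsection{Local descriptions.}

A \emph{code} is a finite family of objects $V$, called \emph{patches}. Each has a support $S_V\subseteq[m]$ and a price $\kappa(V)\ge0$, and
\[
\sum_{V:\,i\in S_V}e^{-\kappa(V)}\le1\qquad\text{for every }i.
\]
Shrinking supports preserves this property. So does taking a disjoint union of boundedly many codes, after adding a constant to each price.

A \emph{description} assigns to each value of $x$ a set $\cV(x)$ of patches from one code. Patches that are never used are discarded. The \emph{price} of the description is $\max_x\sum_{V\in\cV(x)}\kappa(V)$. It is \emph{$\nu$-heavy}, for $\nu\le1$, if $\sum_{i\in S_V}|z_i|^p\ge\nu L$ whenever $V\in\cV(x)$.

\begin{claim}[Merging]\label{cl:merge}
Suppose that always $|\cV(x)|\le K$ and $|S_V|\le sL$, and let $0<\delta\le1\le s$. Call two patches adjacent if their supports share at least $\delta L$ coordinates. Replace $\cV(x)$ by its set of connected components, each supported on the union of its supports. This gives a description whose price is larger by at most $K\log(es/\delta)$. At most $K^2\delta L$ coordinates lie in two components.
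\end{claim}

\begin{proof}
Let $\eta=\delta/(es)$, and price a connected set $W$ by $e^{-\kappa(W)}=\prod_{V\in W}\eta e^{-\kappa(V)}$. Let $Z_n(V)$ be the sum of $e^{-\kappa(W)}$ over connected sets $W\ni V$ of at most $n$ patches. The neighbors of $V$ satisfy $\sum_{V'\sim V}e^{-\kappa(V')}\le s/\delta$. Each component of $W\setminus\{V\}$ contains such a neighbor, so by induction
\[
Z_{n+1}(V)\le\eta e^{-\kappa(V)}\prod_{V'\sim V}(1+Z_n(V'))\le e\eta\,e^{-\kappa(V)} .
\]
Summing over $V$ with $i\in S_V$ proves the code property. The last assertion follows from the definition of adjacency.
\end{proof}

\begin{claim}[Selection]\label{cl:sel}
Consider a $\nu$-heavy description of price $\kappa$ with $|\cV(x)|\le K$, where $K\ge1$. Let the functions $\Theta_V$ satisfy $\int e^{\Theta_V^2/4}d\gamma\le e^b$, where $b\ge1$. Then
\[
\E\sum_{V\in\cV(x)}\Theta_V(g)^2\lesssim\kappa+K(b+\log(1/\nu)).
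\]
In particular, for vectors $v_V$ determined by the patches,
\begin{equation}\label{sel}
\E\sum_{V\in\cV(x)}\ip g{v_V}\lesssim\big(\kappa+K\log(e/\nu)\big)^{1/2}\Big(\E\sum_{V\in\cV(x)}|v_V|^2\Big)^{1/2}.
\end{equation}
\end{claim}

\begin{proof}
Put $\kappa'_V=\kappa(V)+b+\log(1/\nu)$ and $\Xi_V=e^{\Theta_V^2/8-\kappa'_V}$. Then $\Theta_V^2\le8\kappa'_V+8\Xi_V$ and $\|\Xi_V\|_{L_2(\gamma)}\le\nu e^{-\kappa(V)}$. By heaviness and~\eqref{H},
\[
\E\sum_{V\in\cV(x)}\Xi_V\le\frac1{\nu L}\sum_V\sum_{i\in S_V}\beta_i\nu e^{-\kappa(V)}\le1 .
\]
For~\eqref{sel}, take $\Theta_V=\ip g{v_V}/|v_V|$ and apply Cauchy--Schwarz.
\end{proof}

In the next claim, the regularized vectors, their ordering and the layered updates are those of Dai and Kosov~\cite[Lemma 4.2]{DK3}. The truncation between layers is from Pellegrino and Teixeira~\cite{PT}, who use a related regularization. The prices in both papers contain a term $\log L$. We remove it by making the degrees linear in $L$, updating only at sampled indices, and ignoring small overlaps.

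\begin{claim}[Local Approximation]\label{cl:local}
Let $0<\sigma\le1$ and $0<h\le1/2$. There is an $h^C$-heavy description of price $\lesssim h^{-2-\sigma}$ with $|\cV(x)|\le h^{-2}$, whose patches carry vectors $y_V\in[-1,1]^m$ vanishing outside $S_V$, with the following properties. The patches in $\cV(x)$ cover at most $3Lh^{-p}$ coordinates. In expectation, all but $h^{12}L$ coordinates $i$ are \emph{regular}, meaning that either
\begin{itemize}
\item $i$ lies in no patch of $\cV(x)$, and $|z_i|\le Ch$; or
\item $i$ lies in exactly one patch $V\in\cV(x)$, $|z_i|\ge h$, and $|z_i-y_V(i)|\le Ch$.
\end{itemize}
Here the constants may depend on $p$ and $\sigma$.
\end{claim}

\begin{proof}
Fix an integer $R>2/\sigma$. Put $J=\lceil h^{-2/R}\rceil$, $Q=J^R$ and $\lambda=h^p/L$. Let $\delta$ be a sufficiently high constant power of $h$.

\textbf{Regularization.} For integers $0\le a<2Q$ let $1/q_a=1/p-a/(4pQ)$, so that $p\le q_a<2p$. Let $v_{ja}$ minimize
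\[
\tfrac12|v-u_j|^2+\frac\lambda{q_a}\sum_{t\ge j}|\ip{u_t}v|^{q_a},
\]
and let $m_{ja}\in[0,1/2]$ be the minimum. Among all orderings of the indices, choose one that minimizes $\sum_{j,a}m_{ja}$. The first order condition is
\begin{equation}\label{foc}
u_j-v_{ja}=\lambda\sum_{t\ge j}|\ip{u_t}{v_{ja}}|^{q_a-2}\ip{u_t}{v_{ja}}u_t .
\end{equation}
Pairing it with $v_{ja}$ gives $|v_{ja}|\le1$ and $\lambda\sum_{t\ge j}|\ip{u_t}{v_{ja}}|^{q_a}\le1$. Pairing it with $x\in T$, and using H\"older's inequality with $(q_a-1)p/(p-1)\ge q_a$, gives the first bound below. The second follows from strong convexity, because the objective decreases with $a$ on the unit ball:
\begin{equation}\label{reg}
|\ip{u_j-v_{ja}}x|\le h,\qquad|v_{ja'}-v_{ja}|^2\le2(m_{ja'}-m_{ja})\quad(a'<a).
\end{equation}

Let $e_{jt}=\max_a|\ip{u_t}{v_{ja}}|^{q_a}$ for $j\le t$, and $e_{jt}=0$ for $j>t$. The rows of $(\lambda e_{jt})$ sum to at most $2pQ$. So do its columns. Indeed, moving $t$ to the front lowers $\sum_am_{ja}$ by at least $\lambda e_{jt}/(2p)$ for $j<t$ and leaves it unchanged for $j>t$. It changes $\sum_am_{ta}$ from at least $\lambda e_{tt}/(2p)$ to at most $Q$. The bound follows from minimality of the ordering.

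Let $j\le i$, $a'<a$, $\chi=1/q_{a'}-1/q_a$ and $0<\vartheta<1$. For $s,s'\in[0,1]$ we have $s^{1/q_{a'}}s'^{\,1-1/q_a}\le\vartheta^\chi(s+s')+\vartheta^{-2}ss'$, as one sees by distinguishing whether $\min(s,s')\le\vartheta$. Thus~\eqref{foc} gives
\[
|\ip{v_{ia}}{v_{ja'}}|\le e_{ji}^{1/q_{a'}}+\lambda\sum_te_{jt}^{1/q_{a'}}e_{it}^{1-1/q_a}\le(1+4pQ)\vartheta^\chi+\vartheta^{-2}\Gamma_{ji},
\]
where $\Gamma_{ji}=e_{ji}+\lambda\sum_te_{jt}e_{it}$ has row and column sums $\lesssim Q^2Lh^{-p}$.

For $1\le\ell\le R$ put $d_\ell=J^{R-\ell}$, and take $\vartheta=h^{CJ^\ell}$ with $C$ large. Call $(j,i)$ an \emph{$\ell$-edge} if $j\le i$ and $\Gamma_{ji}>\vartheta^2h^2/2$. Each index lies in at most $s_\ell L$ such edges, where $s_\ell=h^{-C'J^\ell}$. For all other pairs $j\le i$,
\begin{equation}\label{sparse}
|\ip{v_{ia}}{v_{ja'}}|\le h^2\qquad\text{whenever }a-a'\ge d_\ell .
\end{equation}

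\textbf{Updates.} Consider tuples indexed by $Q\le a<2Q$, with the inner product averaged over $a$. Put $\mathbf w_j=(v_{ja})_a$, $\mathbf u_{j1}=(v_{j,a-d_1})_a$, and $\mathbf u_{j\ell}=(v_{j,a-d_\ell}-v_{j,a-d_{\ell-1}})_a$ for $\ell\ge2$. Telescoping~\eqref{reg} gives
\[
|\mathbf u_{j\ell}|^2\le J^{1-\ell},\qquad\Big|\mathbf w_j-\sum_\ell\mathbf u_{j\ell}\Big|^2\le1/Q\le h^2 .
\]
Let $I$ contain each index independently with probability $\rho=1/(1+\delta h^2L)$. Start with $\mathbf r=(x)_a$ and scan the indices in order. At $j\in I$, as long as $|\ip{\mathbf w_j}{\mathbf r}|>(R+1)h$, choose $\ell$ with $|\ip{\mathbf u_{j\ell}}{\mathbf r}|>h$. Subtract $\pm hJ^{\ell-1}\mathbf u_{j\ell}$ from $\mathbf r$, with the sign of this inner product. Each update lowers $|\mathbf r|^2\le1$ by at least $h^2J^{\ell-1}$. So the numbers $n_\ell$ of updates in the layers satisfy
\begin{equation}\label{count}
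\sum_\ell n_\ell J^{\ell-1}\le h^{-2}.
\end{equation}

Call $j\notin I$ \emph{missed} if $|\ip{\mathbf w_j}{\mathbf r}|>(R+1)h$ when it is scanned. Membership of $j$ in $I$ is independent of the past. Hence the expected number of missed indices is at most $h^{-2}(1-\rho)/\rho=\delta L$. Call $i$ \emph{crowded} if, for some $\ell$, there are more than $\rho s_\ell L/\delta$ $\ell$-edges $(j,i)$ with $j\in I$. This has probability at most $R\delta$. Fix $I$ so that, on average over $x$, at most $C\delta Lh^{-p}$ indices are missed, or are crowded and have $|z_i|\ge h$. If $x$ has more than $L$ missed indices, give it the empty description. In what follows we consider the other values of $x$.

To an update $(j,\ell,\pm)$ we attach a patch, labelled also by the serial number of the update. Its support consists of the uncrowded $i$ for which $(j,i)$ is an $\ell$-edge. Its entries there are $\pm hJ^{\ell-1}\ip{\mathbf w_i}{\mathbf u_{j\ell}}$. Since $\rho L\le1/(\delta h^2)$, the patches of layer $\ell$ form a code with prices $\lesssim J^\ell\log(1/h)$. Let $y^{(\ell)}$ be the sum of the layer-$\ell$ patches of $x$. By \eqref{reg}, \eqref{sparse} and~\eqref{count},
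\begin{equation}\label{approx}
\Big|z_i-\sum_\ell y^{(\ell)}_i\Big|\le(R+4)h\qquad\text{unless $i$ is missed or crowded.}
\end{equation}

\textbf{Truncation.} Run stages $\ell=R,\dots,1$. At stage $\ell$, merge the patches of layer $\ell$ with the output of the previous stage, using Claim~\ref{cl:merge} with parameter $\delta$. Add the vectors in each component, and keep only the entries of modulus at least $t_\ell=2^{R-\ell}(R+5)h$.

At most $Rh^{-4}\delta L\le L$ coordinates ever lie in two components. Consider any other coordinate $i$ that is not missed. If it is kept at stage $\ell$ and lies in no patch of a layer below $\ell$, then~\eqref{approx} gives
\[
|z_i|\ge t_\ell-\sum_{\ell'>\ell}t_{\ell'}-(R+4)h=h .
\]
So the output of stage $\ell$ covers at most $(h^{-p}+2+h^{-2}s_{\ell-1})L$ coordinates, where $s_0=0$. Consequently stage $\ell$ merges at most $h^{-2}J^{1-\ell}$ patches, each of support at most $Lh^{-CJ^\ell}$. The final price is $\lesssim h^{-2}J\log(1/h)\lesssim h^{-2-\sigma}$.

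Finally, clip all entries to $[-1,1]$, and drop from $\cV(x)$ the patches with $\sum_{S_V}|z_i|^p<\delta L$. An irregular coordinate is missed, or lies in an overlap, or has $|z_i|\ge h$ and was lost through crowding, a dropped patch or an empty description. The expected number of these is $\lesssim\delta Lh^{-2p}$, which is at most $h^{12}L$ by the choice of $\delta$.
\end{proof}

\subsection{Chaining with tangents.}

Put $\alpha=\min\{1,p/2-1\}$, $N_0=\lceil p\rceil+12$ and $\sigma=\alpha/N_0$. For $r\ge1$ let $\cV_r$ be the description from Claim~\ref{cl:local} at accuracy $h_r=2^{-r}$, and let $\cV_0$ be empty. Let $\psi_y$ be the tangent to $s\mapsto|s|^p$ at $y$; note that $\psi_0=0$. Define
\[
f^r_i=\sum_{V\in\cV_r(x)}\psi_{y_V(i)}(z_i).
\]
Then $f^0=0$, and $\E\sum_i(f_i^r-|z_i|^p)^2\lesssim mh_r^4+Lh_r^8\to0$. Theorem~\ref{thm:key} therefore follows by summing the next estimate over $r$.

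\begin{claim}
For every $r\ge1$ we have $\E\ip g{f^r-f^{r-1}}\lesssim h_r^{\alpha/2}\sqrt L$.
\end{claim}

\begin{proof}
Write $h=h_r$, $K=2h^{-2}$, $\tau=h^{14}$ and $\delta=h^{16N_0}$. Merge $\cV_{r-1}$ and $\cV_r$ with parameter $\delta$, and call the components \emph{blocks}. They form an $h^C$-heavy description $\cW$ of price $\lesssim h^{-2-\sigma}$, with $|\cW(x)|\le K$ and $|S_W|\le6Lh^{-p}$. At most $K^2\delta L$ coordinates lie in two blocks. Sums over $W$ range over $\cW(x)$ unless stated otherwise.

We have $f^r-f^{r-1}=\sum_W\Delta_W$ with $\Delta_W=b_W+c_W\circ z$, where $b_W,c_W$ are determined by $W$ and supported on $S_W$. For every $i$, $\sum_W(|c_W(i)|+|\Delta_W(i)|)\lesssim K$. If $i$ lies in exactly one block and is regular at both accuracies, then $|z_i|\ge h$, and Taylor's theorem gives
\[
|c_W(i)|\lesssim h|z_i|^{p-2},\qquad|\Delta_W(i)|\lesssim h^2|z_i|^{p-2}.
\]
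Moreover $\sum_{|z_i|\ge h}|z_i|^{2p-4}\le Lh^{2\alpha-2}$. The other covered coordinates number $\lesssim h^{12}L$ in expectation. Therefore
\begin{equation}\label{norms}
\E\sum_W|c_W|^2\lesssim h^{2\alpha}L,\qquad\E\sum_W|\Delta_W|^2\lesssim h^{2+2\alpha}L .
\end{equation}

Let $M_W=\mathrm{diag}(c_W)U$. Let $P_W$ project onto its left singular vectors with singular value above $\sqrt{\tau L}$. The rank of $P_W$ is at most $|c_W|^2/(\tau L)\lesssim h^{-p-18}$. Put $Y_W=(I-P_W)M_W$, which has operator norm at most $\sqrt{\tau L}$. It also equals $M_W$ multiplied on the right by a projection, so its $i$th row has norm at most $|c_W(i)|$. Now
\begin{align}
\E\ip g{f^r-f^{r-1}}&=\E\sum_W\ip g{b_W+P_W(c_W\circ z)}\label{top}\\
&\quad+\E\sum_W\ip{Y_W^Tg}x .\label{fine}
\end{align}

\textbf{Bound on~\eqref{top}:} Let $z_W^r$ be the sum of $y_V$ over the patches $V\in\cV_r(x)$ that belong to $W$. For $r<t\le N_0r$, let $z_W^t$ be the sum of $y_V$ over $V\in\cV_t(x)$ with $|S_V\cap S_W|\ge\delta L$. On $S_W$ we have $|z_i-z^t_W(i)|\lesssim h_t$, except at irregular coordinates and in ignored overlaps. As $\delta\le h_t^{16}$, the exceptions number $\lesssim h_t^{12}L$ in expectation. Each contributes $\lesssim h_t^{-8}$ to the following sum, so
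\begin{equation}\label{err}
\E\sum_W|c_W\circ(z-z_W^t)|^2\lesssim h_t^2h^{2\alpha}L\qquad(r\le t\le N_0r).
\end{equation}
In~\eqref{top}, write $z=z_W^r+\sum_{r\le t<N_0r}(z_W^{t+1}-z_W^t)+(z-z_W^{N_0r})$.

The first vector, $b_W+P_W(c_W\circ z_W^r)$, is determined by $W$. It equals $\Delta_W-Y_Wx-P_W(c_W\circ(z-z_W^r))$. By \eqref{norms} and~\eqref{err}, the expected sum of the squared norms of these vectors is $\lesssim h^{2+2\alpha}L$. By~\eqref{sel} they contribute $\lesssim h^{\alpha-\sigma/2}\sqrt L$.

For the $t$th increment, merge $\cW$, $\cV_t$ and $\cV_{t+1}$ with parameter $\delta$. The price is $\lesssim h_t^{-2-\sigma}$. The component containing $W$ determines $v_W=P_W(c_W\circ(z_W^{t+1}-z_W^t))$. Since $v_W$ is in the range of $P_W$, we have $|v_W(i)|\le|c_W(i)||v_W|/\sqrt{\tau L}$. Applying Cauchy--Schwarz on the overlaps, we get for any subset of $\cW(x)$
\[
\Big|\sum v_W\Big|^2\le(1+CK^4\delta/\tau)\sum|v_W|^2\lesssim\sum|v_W|^2 .
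\]
So \eqref{sel} and~\eqref{err} bound this increment by $Ch_t^{-\sigma/2}h^\alpha\sqrt L$. The sum over $t<N_0r$ is $\lesssim h^{\alpha/2}\sqrt L$.

For the last term, Claim~\ref{cl:sel} applied to $|P_Wg|/\sqrt{\operatorname{rank}P_W}$ gives $\E\sum|P_Wg|^2\lesssim h^{-p-21}$. By~\eqref{err} and $2N_0\ge p+21$, this term contributes $\lesssim h^\alpha\sqrt L$.

\textbf{Bound on~\eqref{fine}:} Put $\xi_W=Y_W^Tg$, a function of the coordinates $g_{S_W}$. By Gaussian concentration, Claim~\ref{cl:sel} applies with $b=1$ to $(|\xi_W|-|c_W|)_+/\sqrt{\tau L}$. With~\eqref{norms} this gives
\begin{equation}\label{xi}
\E\sum_W|\xi_W|^2\lesssim h^{2\alpha}L .
\end{equation}
The triangle inequality would now lose a factor $\sqrt K$. We show that, when tested against $x$, the vectors $\xi_W$ behave as if they were orthogonal.

Work in the Hilbert space of square integrable random vectors, with $(v,v')=\E\ip v{v'}$. For each block $W$ of the code, let $1_W$ be the indicator of $W\in\cW(x)$, and define the orthogonal projection
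\[
\Pi_Wv=1_W\,\phi_W(g_{S_W}),\qquad\phi_W=\E[v\mid1_W=1,\ g_{S_W}] .
\]
Let $\mathcal A=\sum\Pi_W$ and $\xi=\sum1_W\xi_W$, both summed over the whole code. Since $\|\Pi_Wv\|^2\le\E1_W|v|^2$, we have $0\preceq\mathcal A\preceq K$. If $v$ takes values in $\Lambda T$, then so does $\phi_W$, by convexity, and hence so does $\mathcal Av/K$. As $\Pi_W$ fixes $1_W\xi_W$,
\begin{equation}\label{eig}
(v,\xi)=\E\sum_W\ip{\phi_W}{\xi_W},\qquad(\mathcal Av,\xi)-(v,\xi)=\E\sum_{W\ne W'}\ip{\phi_W}{\xi_{W'}} .
\end{equation}
We will prove that
\begin{equation}\label{cross}
|(\mathcal Av,\xi)-(v,\xi)|\lesssim h\sqrt L\qquad\text{if }\|v\|\le1\text{ and $v$ takes values in }2^KT .
\end{equation}

Assume this for the moment. For $j\le K$, the vector $v_j=(I-\mathcal A/K)^jx$ has norm at most $1$ and takes values in $2^jT$. Applying~\eqref{cross} $K$ times gives
\[
(v_K,\xi)=(1-1/K)^K(x,\xi)+O(h\sqrt L).
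\]
On the other hand, $(v_K,\mathcal Av_K)\le\max_{0\le s\le K}s(1-s/K)^{2K}\le1$. The first identity in~\eqref{eig}, Cauchy--Schwarz and~\eqref{xi} then give $(v_K,\xi)\lesssim h^\alpha\sqrt L$. Hence~\eqref{fine}, which equals $(x,\xi)$, is $\lesssim h^\alpha\sqrt L$.

\textbf{Proof of~\eqref{cross}:} Let $Z_j$ be centered Gaussian vectors with $\sigma_j^2=\E|Z_j|^2\le1$. Since $e^{s^2/4}\le e+|s|^pe^{s^2/4}$,
\begin{equation}\label{max}
\E e^{\max_j|Z_j|^2/4}\le e+C\sum_j\sigma_j^p .
\end{equation}
Fix a block $W$. Take a version of $\phi_W$ with values in $2^KT$ everywhere, and put $\hat\phi=\phi_W/(1+|\phi_W|)$. Let $W'$ range over all blocks of the code with $|S_W\cap S_{W'}|\le K^2\delta L$. Every coordinate lies in at most $e^{Ch^{-3}}$ blocks of the code, because all prices are $\lesssim h^{-3}$. Split $\xi_{W'}=\xi^{\rm out}_{W'}+\xi^{\rm in}_{W'}$ according to the coordinates of $g$ outside and inside $S_W$. We estimate both parts under the measure $\gamma$.

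Given $g_{S_W}$, the variable $\ip{\hat\phi}{\xi_{W'}^{\rm out}}$ is a centered Gaussian with standard deviation at most $|Y_{W'}\hat\phi|\le\sqrt{\tau L}$. By H\"older's inequality and $\hat\phi\in2^KT$,
\[
\sum_{W'}|Y_{W'}\hat\phi|^p\lesssim\sum_{W'}K^p|S_{W'}|^{p/2-1}\sum_{i\in S_{W'}}|\ip{u_i}{\hat\phi}|^p\le e^{Ch^{-3}}(\tau L)^{p/2}.
\]
Next, $\int|\xi^{\rm in}_{W'}|^2d\gamma\lesssim K^2|S_W\cap S_{W'}|\lesssim\tau L$, and these second moments sum to at most $e^{Ch^{-3}}\tau L$. Applying~\eqref{max} to both parts shows that, for a large constant $C$,
\[
\Theta_W=\max_{W'}\frac{|\ip{\hat\phi}{\xi_{W'}}|}{C\sqrt{\tau L}}\qquad\text{satisfies}\qquad\int e^{\Theta_W^2/4}d\gamma\le e^{Ch^{-3}}.
\]
Claim~\ref{cl:sel} gives $\E\sum_W\Theta_W^2\lesssim h^{-5}$. Also $\E\sum_W(1+|\phi_W|)^2\le4K$. So the last sum in~\eqref{eig} is at most $CK\sqrt{\tau L}\sqrt{Kh^{-5}}\lesssim h\sqrt L$ in absolute value.
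\end{proof}

\section{Lower Bounds}\label{sec:lower}

We use the following test. Let $A$ have $m$ rows. Suppose that for every $\sigma\in\{-1,1\}^m$ there are nonnegative combinations $f^+,f^-$ of cost vectors with
\begin{equation}\label{test}
\sigma_i(f_i^+-f_i^-)\ge t\quad\text{for all }i,\qquad\sum_i(f_i^++f_i^-)\le Cm .
\end{equation}
For a coreset $w$, choosing $\sigma_i$ to be the sign of $w_i-1$ gives $t\sum|w_i-1|\le C\eps m$. So if $\eps\le t/(2C)$, every coreset keeps at least half of the rows.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
\textbf{The bound $k/\eps^2$.} Take the rows $e_j+e_{jl}$, for $j\le k$ and $l\le M$, where all the vectors $e_j,e_{jl}$ are orthonormal. Given $\sigma$, put $y_j=M^{-1/2}\sum_l\sigma_{jl}e_{jl}$, and let $F^\pm$ be spanned by the $k$ vectors $e_j\mp y_j$. The squared distance from row $(j,l)$ to $F^\pm$ is $2-(1\mp\sigma_{jl}M^{-1/2})^2/2$. Thus~\eqref{test} holds with $t=cM^{-1/2}$. Take $M=\lfloor c'\eps^{-2}\rfloor$.

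\textbf{The bound for $p>2$.} By the first bound we may assume that $k$ is large. Let $n=\lfloor(k+1)/2\rfloor$, $N=\lceil n^{p/2}\rceil$ and $M=\min\{n,\lfloor c\eps^{-2}\rfloor\}$. Independently for each $j\le N$, draw a uniform unit vector $u_j\in\R^n$ and a uniform orthonormal system $v_{j1},\dots,v_{jM}\in\R^n$. Put $a_{jl}=(u_j,v_{jl})\in\R^{2n}\subseteq\R^{k+1}$.

For fixed $\sigma$, the vectors $y_j=M^{-1/2}\sum_l\sigma_{jl}v_{jl}$ are independent uniform unit vectors. Define
\[
f^\pm_{jl}=\sum_{j'\le N}\big|\ip{u_j}{u_{j'}}\pm\ip{v_{jl}}{y_{j'}}\big|^p .
\]
These are nonnegative combinations of cost vectors of hyperplanes. The term $j'=j$ contributes at least $2M^{-1/2}$ to $\sigma_{jl}(f^+_{jl}-f^-_{jl})$. Given $a_{jl}$, the contributions of the other terms are independent and symmetric. With probability $1-o(1)$, all inner products with $j'\ne j$ are $O(\sqrt{\log n/n})$. By Hoeffding's inequality and a union bound, with probability $1-o(1)$ the total of these contributions is, for every row,
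\[
O\big(\sqrt{N\log n}\,(\log n/n)^{p/2}\big)=o(n^{-1/2}).
\]
Here we used $p>2$. Also $\E f^\pm_{jl}\lesssim1+Nn^{-p/2}\lesssim1$. So~\eqref{test} holds for this $\sigma$, with $t=M^{-1/2}$, with probability at least $1/2$.

Fix the rows so that~\eqref{test} holds for at least half of all sign vectors. By the Sauer--Shelah lemma, these sign vectors realize every pattern on some set of at least $(NM-1)/2$ rows. The test applies to the matrix formed by those rows, and gives the bound $cNM$.
\end{proof}

The second construction uses only hyperplanes. So for $p>2$, Corollary~\ref{cor} is also tight when $d^{-1/2}\le\eps\le c_p$.

\section{Coresets of High Accuracy}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
\textbf{Lower bound.} By Theorem~\ref{thm:lower} we need only the bound $k^{p/2-1}/\eps^2$. A random choice gives $N=\lceil k^{p/2}\rceil$ unit vectors $u_j\in\R^k$ with $\sum_{j,j'}|\ip{u_j}{u_{j'}}|^p\lesssim N$. Take the rows $(u_j,k^{-1/2}e_{jl})$, for $l\le M$, and put $y_j=M^{-1/2}\sum_l\sigma_{jl}e_{jl}$. Let $F_j^\pm$ be spanned by $u_j^\perp\subset\R^k$ and $(u_j,\mp y_j)$. The squared distance from row $(j',l)$ to $F_j^\pm$ is
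\[
\ip{u_j}{u_{j'}}^2+\frac1k-\frac12\Big(\ip{u_j}{u_{j'}}\mp\frac{1_{j=j'}\,\sigma_{jl}}{\sqrt{kM}}\Big)^2 .
\]
Summing the cost vectors over $j$ gives~\eqref{test} with $t=c/\sqrt{kM}$. Take $M=\lfloor c'/(k\eps^2)\rfloor$.

\textbf{Upper bound.} Let $D'=k^{\max\{1,p/2-1\}}$, and let $C_k$ denote constants depending on $k$ and $p$. By Theorem~\ref{thm:vol} it suffices to prove~\eqref{vol} with $D\lesssim D'$ and $C_*=C_k$. We may therefore assume $m\ge C_k$.

Use the normalization~\eqref{resc}. Put $\check u_i=\omega_i^{-1/p}u_i$ and $\check r_i=\omega_i^{-1/p}r_i$, so that $|\check u_i|\le\sqrt k$ and $|\check r_i|\le1$. For a query $F$ let $s=\cost(F)^{-1/p}$ and $X=sX_F$. Its normalized cost vector is $(\omega_iq_i^{p/2})_i$, where
\[
q_i=\big(|\check u_iX|^2+s^2|\check r_i|^2\big)+\big(2s\ip{\check u_iX}{\check r_i}-s^2|\check r_iP_F|^2\big).
\]
Let $\mathcal Q$ consist of these vectors $q$ and $0$. They satisfy $0\le q_i\lesssim k$ and $\sum q_i^{p/2}\le m$. The first bracket lies in a fixed subspace $E_0\subseteq\R^m$ of dimension at most $k^2+1$. The second is linear in $(sX,s^2P_F/\sqrt k)$. It therefore equals $H\zeta$, where $|\zeta|\le1$ and the fixed matrix $H$ has rows of norm $\lesssim\sqrt k$. In the same way $q=\bar H\bar\zeta$, where $|\bar\zeta|\le1$ and $\bar H$ has rows of norm at most $C_k$.

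The dual Sudakov inequality covers the Euclidean unit ball by $\exp(C(\E\|G\|/h)^2)$ balls of radius $h$ in any seminorm, where $G$ is standard Gaussian. So for $h=2^{-r}$, the set $\mathcal Q$ contains an $h$-net of size $\exp(C_kh^{-2})$ for the norm $m^{-1/4}\|\cdot\|_4$. Let $y^r$ be the net point nearest to $q$. Let $\Psi_y(q)$ be the entrywise tangent approximation to $q^{p/2}$ at $y$.

The derivative of $s\mapsto s^{p/2}$ is H\"older continuous of order $\alpha=\min\{1,p/2-1\}$ on bounded sets. Hence
\[
\Psi_{y^r}(q)-\Psi_{y^{r-1}}(q)=b+c\circ\bar H\bar\zeta
\]
has norm at most $C_k\sqrt m\,h^{1+\alpha}$, with $|c|\le C_k\sqrt m\,h^\alpha$. For a fixed pair of net points, these vectors form a set of width at most $C_k|c|$. By Gaussian concentration, the union over all pairs has width at most $C_k\sqrt m\,h^\alpha$. So we can fix $r=r(k,p)$ for which the remainders $q^{p/2}-\Psi_{y^r}(q)$ form a set of width at most $\sqrt m$.

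There are at most $N\le C_k$ net points $y$ at this level, where we take $N\ge2$. Put $M_y=\mathrm{diag}(\frac p2y^{p/2-1})H$. Then
\[
\|M_y\|_F^2\lesssim k\sum_iy_i^{p-2}\lesssim D'm,
\]
using $y_i^{p-2}\le1+y_i^{p/2}$ for $p\le4$ and $y_i\lesssim k$ for $p>4$. Let $E$ be spanned, over all $y$, by $y^{p/2}$, by $y^{p/2-1}\circ E_0$, and by the left singular vectors of $M_y$ with singular value above $\sqrt{m/\log N}$. Then $\dim E\le C_k$.

The projection of $\Psi_y(q)$ onto $E^\perp$ is $P_{E^\perp}M_y\zeta$, and $P_{E^\perp}M_y$ has operator norm at most $\sqrt{m/\log N}$. By Gaussian concentration again, the projection of $Z=\mathrm{conv}\{q^{p/2}:q\in\mathcal Q\}$ onto $E^\perp$ has width $\lesssim\sqrt{D'm}$. Its projection onto $E$ lies in a ball of radius $m$. Applying~\eqref{ury} in $E^\perp$ gives
\[
\vol(Z)\le m^{C_k}\big(C\sqrt{D'/m}\big)^m\le C_k\big(2C\sqrt{D'/m}\big)^m .
\]
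Multiplying by $\prod\omega_i\le(3/m)^m$ proves~\eqref{vol}.
\end{proof}

\section{Conclusion}

Every $\ell_p$ subspace approximation problem has a coreset of $O_p(k^{\max\{1,p/2\}}/\eps^2)$ input rows. This determines the order of the optimal size for $p\le2$. For $p>2$ we determined it for $\eps\ge k^{-1/2}$ and for $\eps\le\eps_0(k,p)$, and the two answers differ. We have not determined the transition between these two ranges. For $p\ne2$ it also remains open whether coresets of these sizes can be found in polynomial time.

\end{document}
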